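\documentclass{amsart}
\usepackage{amsthm, amsmath, amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\cO}{\mathcal O}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\an}{\mathrm{an}}
\newcommand{\sh}{\mathrm{sh}}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\trdeg}{tr.deg}
\DeclareMathOperator{\dist}{dist}

\title[Local uniformization in transcendence defect one]{\bf Local uniformization in positive characteristic for valuations of transcendence defect one}
\author{Claude}
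\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Local uniformization in characteristic $p$ is known in dimension at most three. In arbitrary dimension it is known for valuations of transcendence defect zero. We prove it for all valuations of transcendence defect one, in every dimension and over every perfect field, without extending the function field. This includes all valuations of rational rank $n-1$ on $n$-dimensional varieties. The proof shows that a suitable neighbourhood of the valuation in a non-archimedean curve is a disc over a new coefficient field. It uses a Riemann--Roch count in graded reductions and an approximation theorem for additive polynomials.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{}
We fix a perfect field $k$ of characteristic $p>0$. A {\it function field} is a finitely generated extension of $k$, and all valuations are trivial on $k$. Let $L/k$ have finite transcendence degree, and let $v$ be a valuation of $L$ with ring $\cO_v$, residue field $k(v)$ and value group $\Gamma_v$. The {\it rational rank} of $v$ is $\dim_{\mathbb Q}(\Gamma_v\otimes\mathbb Q)$, and its {\it transcendence defect} is
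$$D(v):=\trdeg(L/k)-\trdeg(k(v)/k)-\dim_{\mathbb Q}(\Gamma_v\otimes\mathbb Q).$$
By Abhyankar's inequality, $D(v)$ is nonnegative and does not increase under restriction to a subfield. The valuations with $D(v)=0$ are the {\it Abhyankar valuations}. The {\it centre} of $v$ on a subring of $\cO_v$ is the prime ideal of elements of positive value. Valuations of rank one are called {\it real} and are written as absolute values.

\subsection{}
Zariski \cite{Zar} proved in 1940 that in characteristic zero every valuation of a function field has a regular centre on a suitable model. In characteristic $p$, this was proved for surfaces by Abhyankar \cite{Ab} (see also Lipman \cite{Lip}) and for threefolds by Cossart and Piltant \cite{CP1,CP2,CP3}. In any dimension it holds after a finite extension of the function field, by de Jong \cite{dJ} and Knaf--Kuhlmann \cite{KK2}. Temkin \cite{Te3} showed that the extension can be taken purely inseparable.

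Less is known in higher dimension if the function field is kept fixed. Knaf and Kuhlmann \cite{KK1} uniformized Abhyankar valuations; other proofs are in \cite{Te3,Tei}. They also treated function fields lying in the completion of an Abhyankar subfield \cite{KK2}. Cutkosky and Mourtada \cite{CM} reduce the multiplicity of a hypersurface along a valuation, assuming that a projection is defectless and that embedded resolution holds in lower dimension.

Temkin's proof proceeds by induction on $D(v)$. Each step rests on a uniformization theorem for curves over valued fields \cite{Te2}, which is close to Kuhlmann's henselian rationality theorem \cite{Ku2}. These theorems require the base of the curve to be deeply ramified or tame. A nontrivially valued Abhyankar function field is neither, so this method extends the function field already at the step $D(v)=1$.

\subsection{}
The problem can be stated as follows.

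\begin{conjecture}[Local uniformization]\label{conj}
Let $v$ be a valuation of a function field $F$, and let $S\subset\cO_v$ be finite. There is a finitely generated $k$-algebra $A$, with $S\subset A\subset\cO_v$ and $\Frac A=F$, which is regular at the centre of $v$.
\end{conjecture}

We call $v$ {\it uniformizable} if this holds for every $S$.

\subsection{}
For real valuations of transcendence defect one we obtain a precise form of the conjecture, which includes monomialization and the elimination of ramification.

\begin{theorem}\label{real}
Let $F$ be a function field of transcendence degree $n$, let $v$ be a real valuation of $F$ with $D(v)=1$, and let $S\subset\cO_v\setminus\{0\}$ be finite. There is a separating transcendence basis $u_1,\dots,u_n\in\cO_v$ of $F$ with the following properties. Let $R$ be the local ring, at the centre of $v$, of the normalization of $k[u_1,\dots,u_n]$ in $F$. Then
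\begin{itemize}
\item[(i)] $R$ is a localization of an \'etale $k[u_1,\dots,u_n]$-algebra;
\item[(ii)] every element of $S$ is a unit of $R$ times a monomial in the $u_i$ with nonnegative exponents.
\end{itemize}
\end{theorem}

There is no condition on $p$, and neither $\Gamma_v$ nor $k(v)$ has to be finitely generated.

To prove the theorem, we view $v$ as a point $x$ of an analytic curve over the completion $K$ of an Abhyankar subfield. The point $x$ has small neighbourhoods $V$ which become unions of discs over a finite extension of $K$. This extension may be wildly ramified, and we do not try to descend from it. We attach to $V$ an integer $\delta(V)\geq0$, the number of gaps in the graded reduction of $\cO(V)$. If $\delta(V)=0$, then $\cO(V)$ has a coefficient field $K_1$, which need not contain $K$, over which the functions on $V$ expand as power series in one variable. A toric modification then produces the ring $R$.

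It remains to find $V$ with $\delta(V)=0$, and there are two cases. If $\Gamma_v$ or $k(v)$ is not finitely generated, Riemann--Roch bounds $\delta(V)$ independently of $V$, while $\delta(V)$ is divisible by an integer which tends to infinity as $V$ shrinks. This count is a relative of the genus bounds of Lipman \cite{Lip} and Green--Matignon--Pop \cite{GMP}. If both are finitely generated, we reduce to an immediate extension of $K$. A persistent gap then gives a system of additive polynomials without a best approximate solution, and we show that no such system exists. This step uses Kaplansky's observation that dominant Taylor terms have $p$-power degree \cite{Kap}. The approximation statement is of the kind proved for $\mathbb F_q((t))$ by van den Dries and Kuhlmann \cite{DK}.

\subsection{}
A valuation $v$ of rank $h$ is a composite of real valuations $v_1,\dots,v_h$, where $v_{i+1}$ lives on the residue field of $v_i$. We call these the {\it components} of $v$. They satisfy $D(v)=\sum_iD(v_i)$. The reduction to rank one of Novacoski and Spivakovsky \cite{NS} gives the following.

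\begin{theorem}\label{general}
A valuation of a function field is uniformizable if each of its components has transcendence defect at most one. In particular, Conjecture \ref{conj} holds whenever $D(v)\leq1$.
\end{theorem}

\begin{corollary}\label{four}
In transcendence degree four, Conjecture \ref{conj} holds except possibly for real valuations of rational rank one or two whose residue field is algebraic over $k$.
\end{corollary}

\begin{remark}
We do not prove Conjecture \ref{conj} in full: real valuations with $D(v)\geq2$ are not treated. To our knowledge, the case $D(v)=1$ was open in every dimension $n\geq4$.
\end{remark}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Preliminaries on monomial fields and virtual discs}

Our references for non-archimedean analysis are \cite{BGR} and \cite{Ber}, and for graded reductions \cite{Te1}.

\subsection{Graded reduction}\label{graded}
For a non-archimedean normed ring or vector space $R$, put
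$$\wt R:=\bigoplus_{s>0}\{a : |a|\leq s\}/\{a : |a|<s\}.$$
A nonzero $a\in R$ has an {\it initial form} $\wt a$, homogeneous of degree $|a|$. If $L$ is a real valued field, then $\wt L$ is a {\it graded field}, that is, its nonzero homogeneous elements are invertible. Graded modules over a graded field are free and have a dimension. Nonzero vectors of a normed $L$-space are orthogonal if and only if their initial forms are linearly independent over $\wt L$.

Suppose a normed space has an orthogonal Schauder basis. Then every finite-dimensional subspace $W$ has an orthogonal basis, so that
\begin{equation}\label{dim}
\dim_{\wt L}\wt W=\dim_LW.
\end{equation}
Indeed, choose $0\neq a\in W$ and a coordinate at which the norm of $a$ is attained. The kernel of this coordinate on $W$ is an orthogonal complement to $La$, and we conclude by induction.

A complete field $L$ is {\it defectless} if $[\wt{L'}:\wt L]=[L':L]$ for all finite extensions $L'$. Equivalently, every such $L'$ has an orthogonal basis over $L$. Finite extensions of defectless fields are defectless. An extension $M/L$ is {\it immediate} if $\wt M=\wt L$.

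\begin{lemma}\label{tensor}
Let $M/L$ be an immediate extension of complete fields, and let $L'/L$ be finite with orthogonal basis $(e_j)$. Then $M\otimes_LL'$ is a field, it is immediate over $L'$, and $(e_j)$ is orthogonal over $M$.
\end{lemma}

\begin{proof}
The norm $|\sum a_je_j|=\max|a_j||e_j|$ on $M\otimes_LL'$ is submultiplicative, and its graded reduction is $\wt{L'}$. Hence the norm is multiplicative, and the finite $M$-algebra $M\otimes_LL'$ is a domain.
\end{proof}

\subsection{Monomial fields}
Let $\ell$ be a trivially valued field of characteristic $p$, and give $t_1,\dots,t_r$ multiplicatively independent absolute values, where $r\geq1$. We call the completion $K$ of $\ell(t_1,\dots,t_r)$ a {\it monomial field}, with coefficient field $\ell$ and variables $t_i$. Its elements are the series $\sum_{\gamma\in\mathbb Z^r}c_\gamma t^\gamma$, $c_\gamma\in\ell$, which have only finitely many terms of absolute value above any given positive number.

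Monomial fields are defectless. This follows from the generalized stability theorem \cite[Thm. 1.1]{Ku1}, together with the fact that stability passes to the completion \cite[\S3.6]{BGR}.

\subsection{Virtual discs}\label{virtual}
Let $K$ be a monomial field. Call $\rho>0$ {\it irrational} if no positive integer power of $\rho$ lies in $|K^\times|$. In this article, a {\it virtual disc} over $K$ is a connected $K$-affinoid space $V$ such that, for some finite Galois extension $K'/K$, the space $V_{K'}$ is a disjoint union of closed discs of irrational radius.

Let $\nu$ be the number of these discs. The Galois group permutes them transitively. Restriction to one of them is therefore an embedding
$$\cO(V)\subset K'\{z/\rho\}$$
which preserves the supremum norm $\|\cdot\|$. In particular this norm is multiplicative, and $\wt{\cO(V)}\subset\wt{K'}[z]$. Since $\rho$ is irrational, a nonzero $a\in\cO(V)$ has a single dominant term $cz^i$. By Weierstrass preparation, $i$ is the number of geometric zeros of $a$ in this disc, counted with multiplicity. Thus $a$ is a unit if and only if $i=0$, and a unit has constant absolute value on $V$.

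Inverting the nonzero homogeneous elements of $\wt{\cO(V)}$ gives a graded field of the form $\Lambda[\tau^{\pm1}]$. Here $\Lambda$ is a graded field between $\wt K$ and $\wt{K'}$, and $\tau$ is a monomial whose degree $e$ in $z$ is positive and minimal. We put $m:=[\Lambda:\wt K]$.

\begin{definition}
The {\it gap number} of $V$ is $\delta(V):=\dim_{\wt K}\big(\Lambda[\tau]/\wt{\cO(V)}\big)$.
\end{definition}

The ring $\Lambda[\tau]$ does not change if $K$ is replaced by a finite extension contained in $\cO(V)$. Hence neither does the condition $\delta(V)=0$.

\begin{lemma}\label{zeros}
We have $m=\nu e$. If $a\in\cO(V)$ is nonzero and $\wt a\in\Lambda\tau^j$, then $\dim_K\cO(V)/(a)=mj$.
\end{lemma}

\begin{proof}
Let $H\subset H'$ be the completed fraction fields of $\cO(V)$ and $K'\{z/\rho\}$. Choose a nonzero non-unit $b\in\cO(V)$. Its norm is irrational, so the closure of $K(b)$ in $H$ is a monomial field. By Weierstrass division, $H'$ is finite over this field. Hence so is $H$, and $H$ is defectless.

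The algebra $H\otimes_KK'$ is the product of the completed fraction fields of the $\nu$ discs. Therefore
$$[K':K]=\nu[H':H]=\nu\,\big[\wt{K'}[z^{\pm1}]:\Lambda[\tau^{\pm1}]\big]=\nu e\,[\wt{K'}:\Lambda]=\frac{\nu e}{m}[K':K],$$
where the last equality holds because $K$ is defectless. Finally, $a$ has $ej$ zeros in each of the $\nu$ discs.
\end{proof}

\subsection{The curve attached to a valuation}\label{data}
Let $F$, $v$ and $S$ be as in Theorem \ref{real}, and let $r$ be the rational rank of $v$. Enlarging $S$, we assume that it generates the field $F$ over $k$.

Choose $s_1,\dots,s_{n-1}\in F$ such that $|s_1|,\dots,|s_r|$ are multiplicatively independent, and the other $s_i$ are units of $\cO_v$ with residues algebraically independent over $k$. We require $F$ to be separable over $E:=k(s_1,\dots,s_{n-1})$. To see that this can be arranged, take a separating transcendence basis $x_1,\dots,x_n$ of $F$ and $b\in F$ with $0<|b|<1$. Replace $s_i$ by $s_i+b^{pN}x_i$. For large $N$ the initial forms are unchanged. The coefficient of $dx_1\wedge\dots\wedge dx_n$ in the new form $ds_1\wedge\dots\wedge ds_{n-1}\wedge dx_n$ is a monic polynomial in $b^{pN}$, so it is nonzero for large $N$.

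The completion $K$ of $E$ is a monomial field. Choose a smooth $E$-algebra $A$ of finite type with $\Frac A=F$ and $S\subset A^\times$. The map $A\otimes_EK\to\wh F$ defines a point $x\in U^{\an}$, where $U$ is a connected component of the smooth curve $\Spec(A\otimes_EK)$. The completed residue field of $x$ is $\wh F$.

Let $\mathbb K$ be the completed algebraic closure of $K$, and let $\bar x\in U_{\mathbb K}^{\an}$ lie over $x$. Since $\wt F$ is algebraic over $\wt K$, the point $\bar x$ has type $1$ or $4$. By the structure theory of smooth analytic curves (\cite[Ch. 4]{Ber}, \cite{BPR}), it has an open neighbourhood $\mathbb D$ isomorphic to an open disc. The closed discs $\bar V\subset\mathbb D$ of irrational radius which contain $\bar x$ form a basis of neighbourhoods of $\bar x$.

\begin{lemma}\label{nbhd}
The image $V\subset U^{\an}$ of such a disc $\bar V$ is an affinoid domain and a virtual disc over $K$. The ring $A$ is dense in $\cO(V)$.
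\end{lemma}

\begin{proof}
Choose $0\neq f\in\cO(U)$ vanishing at a point of $\bar V$ algebraic over $K$, and let $c$ be the maximum of $|f|$ on $\bar V$. On a thin annulus just outside $\bar V$ we have $|f|>c$. Let $a_i$ generate the $K$-algebra $\cO(U)$. For large $M$, consider the affinoid domain
$$W=\{|f|\leq c,\ |a_i|\leq M\text{ for all }i\}.$$
Then $\bar V$ is a connected component of $W_{\mathbb K}$. So $V$ is a connected component of $W$, and $V_{\mathbb K}$ is the disjoint union of the conjugates of $\bar V$. The ring $\cO(U)$ is dense in $\cO(W)$, hence in its direct factor $\cO(V)$. As $E$ is dense in $K$, the ring $A$ is dense too.

The separable closure of $K$ is dense in $\mathbb K$. Hence the components of $V_{\mathbb K}$ are defined over a finite Galois extension of $K$. A function close enough to a coordinate on $\bar V$ is again a coordinate, so a coordinate can also be defined over such an extension.
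\end{proof}

We call these domains the {\it virtual discs around $x$}. They are arbitrarily small. In particular, any given nonzero element of $F$ is a unit on all sufficiently small ones.

\section{From virtual discs to regular local rings}

We keep the notation of Subsection \ref{data}. In this section, $V$ is a virtual disc around $x$ with $\delta(V)=0$.

\subsection{A new coefficient field}

\begin{proposition}\label{coefficient}
There are $t_1,\dots,t_{n-1},T\in A$ and a monomial field $K_1\subset\cO(V)$ such that
$$\cO(V)=K_1\oplus T\cO(V)\quad\text{and}\quad 0<|T(x)|<\|T\|.$$
The variables of $K_1$ are $t_1,\dots,t_r$, and its coefficient field $\ell$ is finite and separable over the purely transcendental field $k(t_{r+1},\dots,t_{n-1})$.
\end{proposition}

\begin{proof}
The graded field $\Lambda$ is finite over $\wt K$. So its group of degrees is free of rank $r$, and its part $\Lambda_1$ of degree $1$ is a function field of transcendence degree $n-1-r$. Since $\wt{\cO(V)}=\Lambda[\tau]$ and $A$ is dense, every nonzero homogeneous element of $\Lambda[\tau]$ is the initial form of an element of $A$. Choose $t_1,\dots,t_r\in A$ whose initial forms lie in $\Lambda$ and whose norms are a basis of its group of degrees. Choose $t_{r+1},\dots,t_{n-1}\in A$ lifting a separating transcendence basis of $\Lambda_1/k$, and $T\in A$ lifting $\tau$.

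A nonzero polynomial over $k$ in $t_1,\dots,t_{n-1}$ has its initial form in $\Lambda$, and is therefore a unit of $\cO(V)$. Apply Hensel's lemma to the minimal polynomial of a primitive element of $\Lambda_1$ over $k(\wt t_{r+1},\dots,\wt t_{n-1})$. This gives a trivially valued field $\ell\subset\cO(V)$, finite and separable over $k(t_{r+1},\dots,t_{n-1})$, which maps isomorphically to $\Lambda_1$. The closure $K_1$ of $\ell(t_1,\dots,t_r)$ in $\cO(V)$ is a monomial field with $\wt{K_1}=\Lambda$.

By Lemma \ref{zeros}, $\cO(V)/(T)$ has dimension $m$ over $K$. Let $M$ be one of its residue fields. Units have constant absolute value on $V$, so evaluation gives a $\wt K$-linear embedding $\Lambda\to\wt M$. Hence $[M:K]\geq m$, which forces
$$M=\cO(V)/(T),\qquad \wt M=\Lambda.$$
Thus $M$ is immediate over $K_1$. The image of $A$ in $M$ is dense and finite over $E$. It is therefore a function field of transcendence degree $n-1$, and so is finite over $k(t_1,\dots,t_{n-1})$. It follows that $M$ is finite over $K_1$. Since $K_1$ is defectless, $M=K_1$.

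Finally, $\|T\|$ is irrational, whereas a power of $|T(x)|\in|F^\times|$ lies in $|K^\times|$. So the inequality $|T(x)|\leq\|T\|$ is strict.
\end{proof}

The projection $\cO(V)\to K_1$ does not increase the norm, since it is evaluation at a point. Iterating the decomposition gives a ring homomorphism
\begin{equation}\label{expansion}
\cO(V)\to K_1[[T]],\qquad a\mapsto\sum_{j\geq0}a_jT^j,\qquad |a_j|\,\|T\|^j\leq\|a\|.
\end{equation}
We identify $K_1$ with a subfield of $\wh F$ by evaluation at $x$. The remainder after $N$ terms has absolute value at most $(|T(x)|/\|T\|)^N\|a\|$ at $x$. Hence the series converges to $a(x)$ in $\wh F$. In particular, the map (\ref{expansion}) is injective on $A$.

\subsection{Algebraization}

\begin{proposition}\label{algebraization}
If some virtual disc $V$ around $x$ has $\delta(V)=0$, then the conclusion of Theorem \ref{real} holds.
\end{proposition}

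\begin{proof}
Write $t=(t_1,\dots,t_{n-1})$. The initial forms of the $t_i$ are $p$-independent in $\Frac\Lambda$, so $t$ is $p$-independent in $K_1$. Thus $K_1/k(t)$ is separable. Moreover $(t,T)$ is $p$-independent in $K_1((T))$, hence in $F$. So it is a separating transcendence basis of $F$.

We shall use the existence of unimodular subdivisions of rational cones \cite[\S2.6]{Ful} in the following form. Suppose a real linear form $\omega$ is positive on $\mathcal C\setminus\{0\}$, where $\mathcal C\subset\mathbb R^N$ is a closed convex cone. Then $\mathbb Z^N$ has a basis on which $\omega\geq0$ and whose nonnegative span contains $\mathcal C$. Indeed, $\omega$ is interior to the dual cone, so it lies in a unimodular cone of dimension $N$ contained in the dual cone.

\smallskip\noindent{\it Step 1: algebraic elements of $K_1$.}
Consider the bases $y=(y_1,\dots,y_r)$ of the group of Laurent monomials in $t_1,\dots,t_r$ for which all $|y_i|<1$. By the fact just recalled, the valuation ring of $\ell(t_1,\dots,t_r)$ is the filtered union of the local rings $\ell[y]_{(y)}$. Its henselization is the union of their henselizations, which lie in the rings $\ell[[y]]\subset K_1$. The henselization of a real valued field is its separable algebraic closure in its completion. Consequently, finitely many nonzero elements of $K_1$ algebraic over $k(t)$ can all be written as a Laurent monomial times a unit of $\ell[[y]]$, for a suitable $y$. For those of absolute value at most $1$, we can make the exponents nonnegative.

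\smallskip\noindent{\it Step 2: Eisenstein's argument.}
Let $g=\sum a_jT^j$ belong to $S$. As $g$ is a unit on $V$, we have $|a_0|=\|g\|=|g(x)|\leq1$. Choose $P\in k[t,T][Y]$ with $P(g)=0$ and $P'(g)\neq0$. The $a_j$ are algebraic over $k(t)$, being the coefficients of an algebraic power series. Let $N$ be the $T$-adic order of $P'(g)$, and write $g=g_0+T^{N+1}h$, where $g_0=\sum_{j\leq N+1}a_jT^j$. Expanding $P(g)=0$ around $g_0$ and dividing by $T^{2N+1}$ gives
$$h=T\,Q(T,h),$$
where $Q$ is a polynomial with coefficients algebraic over $k(t)$.

Apply Step 1 to these coefficients and to $a_0,\dots,a_{N+1}$, for all $g\in S$ together. For large $C$, the substitution $T=(y_1\cdots y_r)^CT'$ turns the equation into one of the same shape with coefficients in $\ell[[y]]$. After increasing $C$, we obtain
\begin{equation}\label{eisenstein}
a_0\in y^\alpha\,\ell[[y]]^\times\ \text{ with }\alpha\in\mathbb N^r,\qquad a_j/a_0\in(y_1\cdots y_r)^{-Cj}\,\ell[[y]].
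\end{equation}

\smallskip\noindent{\it Step 3: a toric chart.}
Define a closed convex cone and a linear form by
\begin{align*}
\mathcal C&:=\big\{(\gamma,j)\in\mathbb R^r\times\mathbb R_{\geq0} : \gamma_i\geq-Cj\text{ for all }i,\ |y|^\gamma\|T\|^j\leq1\big\},\\
\omega(\gamma,j)&:=-\log\big(|y|^\gamma|T(x)|^j\big).
\end{align*}
The form $\omega$ is positive on $\mathcal C\setminus\{0\}$. For $j>0$ this follows from $|T(x)|<\|T\|$, and for $j=0$ from $|y_i|<1$. In particular, only finitely many lattice points of $\mathcal C$ have $\omega$ below a given bound. The series $\sum c_{\gamma,j}y^\gamma T^j$ with $c_{\gamma,j}\in\ell$ and support in $\mathcal C$ form a subring $\mathcal S$ of $K_1[[T]]$. Those with nonzero constant term are units. By (\ref{expansion}) and (\ref{eisenstein}), each $g\in S$ is $y^\alpha$ times a unit of $\mathcal S$.

Choose a basis $u_1,\dots,u_{r+1}$ of the group of Laurent monomials in $y$ and $T$ such that $|u_i(x)|\leq1$, and such that every monomial in $\mathcal S$ has nonnegative exponents in the $u_i$. Let $u_{r+2},\dots,u_n$ be $t_{r+1},\dots,t_{n-1}$. Let $B_0$ and $B_1$ be the local rings, at the centre of the valuation of $\wh F$, of the polynomial rings
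$$k[u_1,\dots,u_n]\subset\ell[u_1,\dots,u_{r+1}]\subset\wh F.$$
Then $B_1$ is a localization of a finite \'etale $B_0$-algebra.

As $\omega$ tends to infinity, the monomials of $\mathcal S$ tend to zero in the adic topology of $B_1$. The inclusion $B_1\subset\wh F$ is continuous for that topology. We thus get ring homomorphisms
$$\mathcal S\to\wh{B_1}\to\wh F,$$
whose composite is summation of the series. After multiplication by a power of $y_1\cdots y_r$, the equation $P(g)=0$ holds in $\mathcal S$. So the image of $g/y^\alpha$ in $\wh{B_1}$ is a unit which is algebraic over $B_1$. The henselization of an excellent normal local domain is algebraically closed in its completion \cite[Thm. 44.1]{Nag}. Hence this image is a unit of $B_1^h$.

The domain $B_1^h$ is algebraic over $B_1$, so it injects into $\wh F$. Inside $\wh F$, each $g\in S$ is therefore a monomial in the $u_i$ times a unit of $B_1^h$. As $S$ generates $F$, we have $F\subset\Frac B_1^h$.

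\smallskip\noindent{\it Step 4: descent to $F$.}
Let $R$ be as in Theorem \ref{real}. The ring $B_1^h$ is normal and is dominated by the valuation ring of $\wh F$, so we have local inclusions $B_0\subset R\subset B_1^h$. They induce maps of strict henselizations
$$B_0^{\sh}\to R^{\sh}\to B_1^{\sh}=B_0^{\sh}$$
whose composite is the identity. The ring $R^{\sh}$ is a normal local domain of the same dimension as $B_0^{\sh}$. So the second map, which is surjective, is an isomorphism. This proves (i). By faithful flatness $F\cap R^{\sh}=R$, and (ii) follows.
\end{proof}

\section{The case of an infinite graded extension}

We keep the notation of Subsection \ref{data}. Let $X$ be the regular projective curve over $K$ containing $U$. Fix an effective divisor $\Delta$ with support $X\setminus U$, and let $d>0$ be its degree over $K$.

\subsection{A uniform bound}

\begin{lemma}\label{bound}
Every virtual disc $V$ around $x$ satisfies $\delta(V)\leq d-\chi(\cO_X)$.
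\end{lemma}

\begin{proof}
Let $N\geq0$ be such that $m$ divides $N+1$, and put $J:=(N+1)d/m$. Consider
$$W:=H^0(X,\cO(N\Delta))\subset\cO(V).$$
Let $0\neq a\in W$, with $\wt a\in\Lambda\tau^j$. The divisor of zeros of $a$ on $U$ has degree at most $Nd$. By Lemma \ref{zeros} we get $mj\leq Nd$, hence $j<J$. Therefore
$$\wt W\subset\bigoplus_{0\leq j<J}\Lambda\tau^j,$$
and the right-hand side has dimension $(N+1)d$ over $\wt K$.

Since $K$ is defectless, $K'\{z/\rho\}$ has an orthogonal Schauder basis over $K$. By (\ref{dim}) and Riemann's inequality,
$$\dim_{\wt K}\wt W=\dim_KW\geq Nd+\chi(\cO_X).$$
So the image of $\bigoplus_{j<J}\Lambda\tau^j$ in $\Lambda[\tau]/\wt{\cO(V)}$ has dimension at most $d-\chi(\cO_X)$. Now let $N$ tend to infinity.
\end{proof}

\subsection{Vanishing of the gap number}

\begin{proposition}\label{infinite}
If $[\wt F:\wt K]=\infty$, then $\delta(V)=0$ for all sufficiently small virtual discs $V$ around $x$.
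\end{proposition}

\begin{proof}
Choose $b_1,\dots,b_N\in F^\times$ with initial forms linearly independent over $\wt K$, where $N>d-\chi(\cO_X)$. Let $V$ be so small that the $b_i$ are units on $V$.

The initial forms of the units of $\cO(V)$ span a graded field $\Lambda^\circ\subset\wt{\cO(V)}$. Evaluation at $x$ embeds it $\wt K$-linearly in $\wt F$, and the image contains the initial forms of the $b_i$. Thus $[\Lambda^\circ:\wt K]\geq N$. The quotient $\Lambda[\tau]/\wt{\cO(V)}$ is a graded $\Lambda^\circ$-module. If it were nonzero, its dimension over $\wt K$ would be at least $N$, contrary to Lemma \ref{bound}.
\end{proof}

\section{The case of an immediate extension}

In this section $K$ is any monomial field, with coefficient field $\ell$ and variables $t_1,\dots,t_r$.

\subsection{Approximation by additive polynomials}
The value group of $K$ is dense when $r\geq2$. The next lemma uses its finite generation in place of discreteness.

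\begin{lemma}\label{additive}
Let $W_1$, $W_2$ be finite-dimensional normed $K$-spaces with orthogonal bases. Let $q$ be a power of $p$, and let $I=\{1,p,p^2,\dots,q\}$. For $i\in I$, let $\Phi_i:W_1\to W_2$ be an additive map with $\Phi_i(\lambda b)=\lambda^i\Phi_i(b)$ for $\lambda\in K$. Assume that, for all $b$,
$$\|\Phi_i(b)\|\leq\|b\|^i\quad(i\in I),\qquad \|\Phi_q(b)\|=\|b\|^q.$$
Put $\Phi=\sum_i\Phi_i$. If $h\in W_2$ satisfies $\inf_b\|h+\Phi(b)\|\leq1$, then $\|h+\Phi(b)\|\leq1$ for some $b\in W_1$.
\end{lemma}

\begin{proof}
The hypotheses give
\begin{equation}\label{size}
\|\Phi(b)\|=\|b\|^q\ \text{ if }\|b\|>1,\qquad\|\Phi(b)\|\leq1\ \text{ if }\|b\|\leq1.
\end{equation}
Fix orthogonal bases. Every vector has a unique expansion into terms $ct^\gamma\epsilon$, with $c\in\ell$ and $\epsilon$ a basis vector. Call a vector {\it pure} if all its nonzero terms have the same norm. The norms of all nonzero terms lie in a finitely generated subgroup $G$ of $\mathbb R_{>0}$. Fix a norm on the real vector space $G\otimes\mathbb R$, and call it the {\it height}. Only finitely many elements of $G$ have height below a given bound.

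For a basis vector $\epsilon$ of $W_1$, let $\Phi_i^0(\epsilon)$ be the sum of the terms of $\Phi_i(\epsilon)$ of norm exactly $\|\epsilon\|^i$. Extend $\Phi_i^0$ additively, with $\Phi^0_i(\lambda b)=\lambda^i\Phi^0_i(b)$, and put $\Phi^0=\sum_i\Phi_i^0$. If $b$ is pure of norm $s$, then $\Phi_i^0(b)$ is zero or pure of norm $s^i$. There is $\theta\in(0,1)$ such that
$$\|\Phi_i(b)-\Phi_i^0(b)\|\leq\theta\|b\|^i\quad\text{for all $i$ and $b$}.$$

The hypothesis on $h$ and the conclusion depend only on the class of $h$ modulo the sum of $\Phi(W_1)$ and the closed unit ball. So we may assume that $\|h\|\leq1/\theta$ and that $h$ has finitely many terms. Let $B$ bound the heights of the norms of these terms.

Suppose $\|h\|>1$, and choose $b$ with $\|h+\Phi(b)\|<\|h\|$. By (\ref{size}), $s:=\|b\|$ satisfies $s^q=\|h\|$. Let $b^0$ be the sum of the terms of $b$ of norm $s$, and put
$$h':=h+\Phi^0(b^0).$$
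We have $\|\Phi(b^0)-\Phi^0(b^0)\|\leq\theta s^q\leq1$, so $h'$ lies in the class of $h$. We also have $\|\Phi(b-b^0)\|<s^q$, so $\|h'\|<\|h\|$. The terms of $\Phi^0(b^0)$ have norms $s^i$ with $i\leq q$. The height of $s^i$ is $i/q$ times that of $\|h\|$, and is therefore at most $B$.

Thus $h'$ satisfies the same assumptions as $h$, with the same $B$, and has smaller norm. The possible norms form a finite set. After finitely many repetitions we reach a vector of norm at most $1$.
\end{proof}

\subsection{A function with one zero}

\begin{proposition}\label{immediate}
Let $V$ be a virtual disc over $K$, split by a finite Galois extension $K'$. Let $x\in V$ be a point whose completed residue field $M$ is immediate over $K$. Then:
\begin{itemize}
\item[(i)] $V_{K'}$ is a single disc, with a single point $x'$ over $x$;
\item[(ii)] there are a closed subdisc of $V_{K'}$ of irrational radius containing $x'$, and a function in $\cO(V)$ which has exactly one zero in this subdisc, counted with multiplicity.
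\end{itemize}
\end{proposition}

\begin{proof}
Let $(e_j)$ be an orthogonal basis of $K'/K$. By Lemma \ref{tensor}, $M':=M\otimes_KK'$ is a field, so $x$ has a single preimage. Each disc of $V_{K'}$ contains a preimage, which proves (i).

Write $\cO(V)\otimes_KK'=K'\{z/\rho_*\}$, and decompose the coordinate as
\begin{equation}\label{sum}
z=\sum_jP_j,\qquad P_j=e_jz_j,\qquad z_j\in\cO(V).
\end{equation}
We regard the $P_j$ as power series in $z$. Put $\xi:=z(x')\in M'$ and $\rho_0:=\dist(\xi,K')$. Then $\rho_0\leq|\xi|<\rho_*$. The $e_j$ are orthogonal over $M$, and $P_j(\xi)\in e_jM$. Hence
\begin{equation}\label{distance}
\dist(P_j(\xi),e_jK)\leq\rho_0\quad\text{for all }j.
\end{equation}

If $\rho_0=0$, then $\xi\in K'$ and all $z_j(x)\in K$. Some $P_j$ has nonzero derivative at $\xi$. The function $z_j-z_j(x)$ then has exactly one zero in a small disc around $\xi$. From now on we assume $\rho_0>0$.

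\smallskip\noindent{\it Step 1: the distance $\rho_0$ is not attained.}
Since $M'/K'$ is immediate, any approximation to $\xi$ from $K'$ can be improved. Thus
\begin{equation}\label{strict}
|\xi-a|>\rho_0\quad\text{for all }a\in K'.
\end{equation}
The same holds for $a$ in a finite extension $K''$ of $K'$. To see this, apply Lemma \ref{tensor} to an orthogonal basis of $K''/K'$ containing $1$.

For $\rho_0<\rho\leq\rho_*$, let $D_\rho\subset V_{K'}$ be the closed disc of radius $\rho$ containing $x'$. It has a centre in $K'$. We have just shown that no algebraic point lies in all the $D_\rho$. So a nonzero $f\in K'\{z/\rho_*\}$ has no zero in $D_\rho$ for $\rho$ close to $\rho_0$. Writing $f^{[i]}$ for the Hasse derivatives, we get
\begin{equation}\label{dominant}
|f(\xi)|>|f^{[i]}(\xi)|\,\rho_0^i\quad\text{for all }i\geq1.
\end{equation}

\smallskip\noindent{\it Step 2: critical indices.}
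Put $c_{ji}:=|P_j^{[i]}(\xi)|$ for $i\geq1$. If $P_j$ is nonconstant, apply (\ref{dominant}) to $P_j-e_j\lambda$ for $\lambda\in K$, and use (\ref{distance}). This gives, for all $j$ and $i$,
$$c_{ji}\,\rho_0^i\leq\rho_0.$$
Call $(j,i)$ {\it critical} if equality holds. There are finitely many critical pairs, since $\rho_0<\rho_*$. Some pair $(j,1)$ is critical, since $\sum_jP_j^{[1]}=1$.

If $(j,i)$ is critical, then $i$ is a power of $p$. Otherwise, let $i'<i$ be the largest power of $p$ dividing $i$. Then $\binom{i}{i'}$ is prime to $p$. Applying (\ref{dominant}) to $P_j^{[i']}$ gives $c_{ji'}\rho_0^{i'}>c_{ji}\rho_0^i=\rho_0$, which is impossible.

Let $q$ be the largest $i$ occurring in a critical pair. Fix $\rho_1\in(\rho_0,\rho_*)$ so close to $\rho_0$ that
\begin{itemize}
\item[(a)] $c_{ji}\rho_1^i<\rho_0$ for all pairs which are not critical;
\item[(b)] for $1\leq i\leq q$, each $P_j^{[i]}$ is zero or has no zero in $D_{\rho_1}$.
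\end{itemize}

Suppose $q=1$. Take $j$ with $c_{j1}=1$ and an irrational $\rho\in(\rho_0,\rho_1)$. By (\ref{distance}) there is $\lambda\in K$ with $|P_j(\xi)-e_j\lambda|<\rho$. In the expansion of $P_j-e_j\lambda$ at $\xi$, the linear term strictly dominates on $D_\rho$. So $z_j-\lambda$ has exactly one zero there, and (ii) holds.

\smallskip\noindent{\it Step 3: the case $q>1$ does not occur.}
Suppose $q>1$, let $I=\{1,p,\dots,q\}$, and fix $a\in K'$ with $|\xi-a|\leq\rho_1$. By (b), $|P_j^{[i]}(a)|=c_{ji}$ for $i\leq q$. For $i>q$, re-expansion at $\xi$ and (a) give
$$|P_j^{[i]}(a)|\,\rho_1^i\leq\max_{l\geq i}c_{jl}\rho_1^l<\rho_0.$$
Hence, for $b\in K'$ with $|b|\leq\rho_1$,
\begin{equation}\label{taylor}
\Big|P_j(a+b)-P_j(a)-\sum_{i\in I}P_j^{[i]}(a)\,b^i\Big|<\rho_0.
\end{equation}

Let $W_1=K'$, with the absolute value divided by $\rho_0$. Let $W_2=\bigoplus_jK'/e_jK$, with the maximum of the quotient norms divided by $\rho_0$. Both have orthogonal bases. Define
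$$h:=\big(P_j(a)\bmod e_jK\big)_j,\qquad\Phi_i(b):=\big(P_j^{[i]}(a)\,b^i\bmod e_jK\big)_j.$$
We check the hypotheses of Lemma \ref{additive}. The inequality $\|\Phi_i(b)\|\leq\|b\|^i$ follows from $c_{ji}\rho_0^i\leq\rho_0$.

For $b\neq0$, put $\mu:=\max_j|P_j^{[q]}(a)b^q|=\rho_0\|b\|^q$. Suppose that $\|\Phi_q(b)\|<\|b\|^q$. Then there are $\lambda_j\in K$ with $|P_j^{[q]}(a)b^q-e_j\lambda_j|<\mu$ for all $j$, and so $\max_j|e_j\lambda_j|=\mu$. But $\sum_jP_j^{[q]}=0$, by (\ref{sum}) and $q>1$. Thus $|\sum_je_j\lambda_j|<\mu$, contrary to orthogonality. Hence $\|\Phi_q(b)\|=\|b\|^q$.

Finally, for $\rho\in(\rho_0,\rho_1)$, choose $b_\rho\in K'$ with $|\xi-a-b_\rho|\leq\rho$. Then $|b_\rho|\leq\rho_1$, and
$$|P_j(a+b_\rho)-P_j(\xi)|\leq\max_ic_{ji}\rho^i\leq\rho_0(\rho/\rho_0)^q.$$
Together with (\ref{distance}) and (\ref{taylor}), this gives $\|h+\Phi(b_\rho)\|\leq(\rho/\rho_0)^q$. The right-hand side tends to $1$ as $\rho\to\rho_0$.

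Lemma \ref{additive} now provides $b\in K'$ with $\|h+\Phi(b)\|\leq1$. Then $\|\Phi(b_\rho-b)\|\leq(\rho/\rho_0)^q$, so $|b_\rho-b|\leq\rho$ by (\ref{size}). It follows that $|\xi-a-b|\leq\rho$ for all $\rho>\rho_0$. This contradicts (\ref{strict}).
\end{proof}

\section{Proof of the real version (Theorem \ref{real})}

By Proposition \ref{algebraization}, it suffices to make the choices of Subsection \ref{data} so that some virtual disc around $x$ has gap number zero.

\subsection{The value group or the residue field is not finitely generated}
In this case $[\wt F:\wt K]=\infty$ for every choice of $E$, and Proposition \ref{infinite} applies.

\subsection{Both are finitely generated}
Choose $s_1,\dots,s_r$ whose absolute values are a basis of $|F^\times|$. Choose $s_{r+1},\dots,s_{n-1}$ whose residues are a separating transcendence basis of $k(v)/k$. The perturbation in Subsection \ref{data} preserves these properties.

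Let $a\in F$ lift a nonzero primitive element of $k(v)$ over the residue field of $K$. Let $P$ be the minimal polynomial of this element, viewed over $k(s_{r+1},\dots,s_{n-1})$. On a small virtual disc $V$ around $x$, we have $\|a\|=1$ and $\|P(a)\|<1$, and $P'(a)$ is a unit of norm $1$. By Hensel's lemma, $P$ has a root in $\cO(V)$. This root generates a monomial field $K^+\subset\cO(V)$, finite and separable over $K$. Evaluation at $x$ makes $\wh F$ an immediate extension of $K^+$.

Now regard $V$ as a virtual disc over $K^+$, and apply Proposition \ref{immediate}(ii). By Lemma \ref{nbhd}, the image $V_1$ of the resulting subdisc is again a virtual disc around $x$. We compute its invariants over $K^+$. Proposition \ref{immediate}(i) gives $\nu=1$. The function with one zero gives $e=1$, and we may take its initial form as $\tau$. By Lemma \ref{zeros} we have $m=1$, that is, $\Lambda=\wt{K^+}$. So $\wt{\cO(V_1)}$ contains both $\Lambda$ and $\tau$, and $\delta(V_1)=0$. This proves Theorem \ref{real}. \qed

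\section{Proof of the general version (Theorem \ref{general})}

\subsection{Composite valuations}
The following lemma is the inductive step of \cite{NS}. We include a proof in the form that we need.

\begin{lemma}\label{composite}
Let $v$ be the composite of a valuation $v_1$ of a function field $F$ with a valuation $v'$ of $k(v_1)$. Suppose that $v_1$ is uniformizable, and that so is the restriction of $v'$ to every function field contained in $k(v_1)$. Then $v$ is uniformizable.
\end{lemma}

\begin{proof}
Let $S\subset\cO_v$ be finite. Choose a finitely generated subalgebra of $\cO_{v_1}$ with fraction field $F$ whose generators include $S$, and whose local ring $R_1$ at the centre of $v_1$ is regular. The maximal ideal of $\cO_{v_1}$ lies in $\cO_v$. So a generator which is not in $\cO_v$ is a unit of $R_1$, and we replace it by its inverse. We obtain $A$ with $S\subset A\subset\cO_v$ and $A_{\mathfrak p}=R_1$, where $\mathfrak p$ is the centre of $v_1$.

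By hypothesis, there is a finitely generated algebra $B$ with
$$A/\mathfrak p\subset B\subset\cO_{v'}\cap\Frac(A/\mathfrak p)$$
which is regular at the centre $\mathfrak q$ of $v'$. Lifts of its generators to $R_1$ lie in $\cO_v$. Adjoining them to $A$, we may assume that $A/\mathfrak p=B$.

Let $y_1,\dots,y_s\in\mathfrak p$ be a regular system of parameters of $R_1$. Choose $a\in A\setminus\mathfrak p$ with $a\mathfrak p\subset(y_1,\dots,y_s)$, and put
$$A':=A[y_1/a,\dots,y_s/a]\subset\cO_v\cap R_1.$$
The ideal $\mathfrak p'$ of $A'$ generated by the $y_i/a$ contains $\mathfrak p$. Thus $A'/\mathfrak p'$ is a quotient of $B$. It also maps onto $B$ through the residue field of $R_1$, so it equals $B$. Hence $\mathfrak p'$ is the centre of $v_1$ on $A'$, and has height $s$. The local ring of $A'$ at the centre of $v$ has dimension at least $s+\dim B_{\mathfrak q}$, and its maximal ideal is generated by that many elements. It is therefore regular.
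\end{proof}

\subsection{Conclusion}
Every Abhyankar valuation of a function field over a perfect field is uniformizable \cite[Thm. 1.1]{KK1}. Together with Theorem \ref{real}, this proves Theorem \ref{general} in rank at most one. Its hypothesis passes to subfields, because each component of a restricted valuation is a restriction of a component of the original one. The general case follows from Lemma \ref{composite} by induction on the rank. \qed

\begin{proof}[Proof of Corollary \ref{four}]
By \cite[Thm. 1.1]{CP3}, every integral, separated, quasi-excellent noetherian scheme of dimension at most three admits a proper birational morphism from a regular scheme. So all valuations in transcendence degree at most three are uniformizable. So are the valuations in transcendence degree four whose residue field is transcendental over $k$: once $S$ contains an element with transcendental residue, the local ring at the centre has dimension at most three.

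Lemma \ref{composite} then covers all valuations of rank at least two. Among the remaining real valuations, those of rational rank three or four have $D(v)\leq1$, and Theorem \ref{general} applies.
\end{proof}

\begin{remark}
The assumption $D(v)=1$ lets us take a monomial field as the base of the curve. Lemmas \ref{zeros} and \ref{bound} use that this base is defectless, and Lemma \ref{additive} uses that its value group is finitely generated. Both properties can fail for the base of a curve fibration when $D(v)\geq2$.
\end{remark}

\end{document}
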